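\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\bv}{\mathbf v}
\newcommand{\bu}{\mathbf u}
\newcommand{\bn}{\mathbf n}
\newcommand{\bj}{\mathbf j}
\newcommand{\bk}{\mathbf k}
\newcommand{\bF}{\mathbf F}
\newcommand{\ka}{\boldsymbol\kappa}
\newcommand{\fe}{\mathfrak e}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cX}{\mathcal X}
\newcommand{\ddt}{\frac{d}{dt}}
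\DeclareMathOperator{\Div}{div}

\title{Sharp Interface Limit of Stokes/Cahn--Hilliard and\\
Navier--Stokes/Cahn--Hilliard Systems:\\ Optimal Rate for General Initial Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a Stokes/Cahn--Hilliard system, and the Navier--Stokes/Cahn--Hilliard
system for two fluids of different densities, in any dimension $N\ge2$ as the
interface thickness $\eps$ tends to zero. We show that every weak solution
which starts close to a smooth solution of the sharp interface problem, in phase
and in energy, stays close to it on its whole interval of smoothness. The $L^1$-error
of the phase is bounded by a constant times the sum of $\eps$, the initial
$L^1$-errors and the initial excess of energy. The error of the velocity obeys the
same bound in $L^2(0,T_0;L^r)$ for some $r>1$. The order $\eps$ is optimal for the
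phase. In the Stokes case convergence persists when droplets vanish. For Neumann
boundary conditions the excess of energy cannot be omitted from the estimate.
The proof combines a relative energy with two duality arguments and needs neither
approximate solutions nor a spectral estimate.
\end{abstract}

\section{Introduction and Overview}

The boundary between two immiscible fluids can be modelled as a hypersurface,
which leads to a free boundary problem, or as a layer whose thickness is
proportional to a parameter $\eps>0$. Models of the second kind remain meaningful
when droplets merge or vanish. To justify them one has to show that they
approximate the free boundary problem as $\eps\to0$, preferably with an error
bound and without a special preparation of the initial values. The standard
diffuse interface models are model~H \cite{HH} for equal densities and its
extension to different densities by Abels, Garcke and Gr\"un \cite{AGG}. Both
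couple the Navier--Stokes equations to a Cahn--Hilliard equation.

For the Cahn--Hilliard equation alone, Alikakos, Bates and Chen \cite{ABC} proved
convergence to smooth solutions of the Mullins--Sekerka problem by expansions of
high order and a spectral estimate. Chen \cite{Chen} obtained varifold solutions
as limits of subsequences, and the latter approach was extended to the coupled
models in \cite{AR,AL}. It gives no rate. The first result with rates for a
coupled system is due to Abels and Marquardt \cite{AM1,AM2}. They treat a
Stokes/Cahn--Hilliard system in two dimensions with a quartic potential. Their
theorem holds on a sufficiently short time interval, for initial values within
$C^1$-distance $O(\eps^M)$, $M\ge4$, of a specially constructed expansion. An
extension of the expansion method to model~H is announced in \cite{AFLM}.

A different line of work starts from the relative energy of Fischer, Laux and
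Simon \cite{FLS}. It was applied to a Navier--Stokes/Allen--Cahn system in
\cite{HL}, and a related functional gives weak-strong uniqueness for the
Mullins--Sekerka problem \cite{FHLS}. Very recently Dong \cite{Dong} proved for
the Cahn--Hilliard equation without flow, with quartic potential, constant
mobility and Neumann conditions, that the $L^1$-error is bounded linearly by
$\eps$ and the initial errors in phase and energy. This is the work closest to
ours in method. We prove an estimate of this kind for the coupled systems.

Let $\Omega\subset\R^N$, $N\ge2$, be a bounded smooth domain. In
$\Omega\times(0,T_0)$ we consider
\begin{align}
\partial_t(\rho(c^\eps)\bv^\eps)+\Div(\bv^\eps\otimes\bj^\eps)
-\Div(2\nu(c^\eps)D_s\bv^\eps)+\nabla p^\eps&=\mu^\eps\nabla c^\eps,
\qquad \Div\bv^\eps=0,\label{eq:NS}\\
\partial_tc^\eps+\bv^\eps\cdot\nabla c^\eps&=\Div(b(c^\eps)\nabla\mu^\eps),\label{eq:CH1}\\
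\mu^\eps&=-\eps\Delta c^\eps+\eps^{-1}f'(c^\eps).\label{eq:CH2}
\end{align}
Here $D_s$ is the symmetric gradient, $\rho(s)=\bar\rho+\rho's$ is the density and
$\bj^\eps=\rho(c^\eps)\bv^\eps-\rho'b(c^\eps)\nabla\mu^\eps$ is the mass flux. On
$\partial\Omega$ we impose, with a fixed $\alpha_0>0$, one of the conditions
\begin{gather}
(-2\nu(c^\eps)D_s\bv^\eps+p^\eps\mathbf I)\bn_{\partial\Omega}=\alpha_0\bv^\eps,
\quad\mu^\eps=0,\quad c^\eps=-1,\tag{D}\\
\bv^\eps=0,\quad\bn_{\partial\Omega}\cdot\nabla\mu^\eps
=\bn_{\partial\Omega}\cdot\nabla c^\eps=0.\tag{N}
\end{gather}
The system of \cite{AM1} is the case $N=2$, $\rho\equiv0$, $\nu\equiv b\equiv1$
with (D) and a quartic $f$. The free energy and the surface tension constant are
\[
E^\eps(c)=\int_\Omega\frac\eps2|\nabla c|^2+\frac1\eps f(c)\,dx,\qquad
\sigma=\frac12\int_{-1}^1\sqrt{2f(s)}\,ds .
\]

In the limit, a closed hypersurface $\Gamma_t\subset\Omega$ separates two open sets
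$\Omega^\pm(t)$. Let $\chi=\pm1$ in $\Omega^\pm(t)$, let $\bn$ be the unit normal
pointing into $\Omega^+(t)$, and let $V$ be the normal velocity and
$H=-\Div_{\Gamma_t}\bn$ the mean curvature. We write $[g]=g^+-g^-$ for jumps,
$|\Gamma_t|$ for the area, and $\bj=\rho(\chi)\bv-\rho'b(\chi)\nabla\mu$. The limit
problem is
\begin{equation}\label{eq:limit}
\begin{aligned}
\rho(\chi)\partial_t\bv+\bj\cdot\nabla\bv-\nu(\chi)\Delta\bv+\nabla p=0,\quad
\Div\bv=0,\quad\Delta\mu&=0&&\text{in }\Omega^\pm(t),\\
[\bv]=0,\qquad[2\nu(\chi)D_s\bv-p\mathbf I]\bn&=-2\sigma H\bn&&\text{on }\Gamma_t,\\
\mu=\sigma H,\qquad-V+\bn\cdot\bv&=\tfrac12[b(\chi)\bn\cdot\nabla\mu]&&\text{on }\Gamma_t,
\end{aligned}
\end{equation}
together with the conditions for $\bv,p,\mu$ in (D) or (N).

\begin{assumption}\label{ass}
$I\subseteq\R$ is a closed interval with $[-1,1]$ in its interior. The potential $f$ is
continuous on $I$ and $C^2$ in the interior, $f(\pm1)=0$, and
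$f(s)\ge c_f(|s|-1)^2$ on $I$ with $c_f>0$. The functions $\nu,b$ are Lipschitz on $I$ and
lie between positive constants. We are in one of two cases:
\begin{itemize}
\item the \emph{Stokes case}: $\rho\equiv0$, with {\rm(D)} or {\rm(N)};
\item the \emph{inertial case}: $\rho$ lies between positive constants on $I$, with {\rm(N)}.
\end{itemize}
$(\Gamma,\bv,p,\mu)$ is a smooth solution of \eqref{eq:limit} on $[0,T_0]$: the
hypersurfaces $\Gamma_t\neq\emptyset$ are compact and evolve smoothly, and
$\bv,p,\mu$ are smooth in the closure of each space-time phase. The function
$\chi$ is constant near $\partial\Omega$, and equals $-1$ there in case {\rm(D)}.
In the inertial case the sets $\Omega^\pm(t)$ are connected.
\end{assumption}

This covers the quartic potentials and, after rescaling its wells to $\pm1$, the
logarithmic potential. The inertial case contains model~H and the model of \cite{AGG}.
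We measure the initial error by
\begin{equation}\label{eq:eta}
\eta:=\eps+\|c_0^\eps-\chi(0)\|_{L^1}+\big(E^\eps(c_0^\eps)-2\sigma|\Gamma_0|\big)_+
+\|\bv_0^\eps-\bv(0)\|_{L^1}+\|\bv_0^\eps-\bv(0)\|_{L^2}^2,
\end{equation}
where the last two terms are omitted in the Stokes case. Our main result is the following.

\begin{thm}\label{Main}
Let Assumption \ref{ass} hold, and let $q=40N^2$ and $q'=q/(q-1)$. There are
$\eta_0,C>0$, depending only on $\Omega$, the coefficients and the smooth
solution, such that for every $\eps>0$ every weak solution of
\eqref{eq:NS}--\eqref{eq:CH2} (Definition \ref{def:weak}) with $\eta\le\eta_0$ satisfies
\begin{subequations}\label{eq:Main}
\begin{align}
\sup_{0\le t\le T_0}\Big(\|c^\eps-\chi\|_{L^1(\Omega)}
+\big|E^\eps(c^\eps)-2\sigma|\Gamma_t|\big|\Big)&\le C\eta,\label{eq:Main1}\\
\|\bv^\eps-\bv\|_{L^2(0,T_0;L^{q'}(\Omega))}&\le C\eta,\label{eq:Main2}\\
\sup_{0\le t\le T_0}\int_\Omega\rho(c^\eps)|\bv^\eps-\bv|^2\,dx
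+\|(\bv^\eps-\bv,\mu^\eps-\mu)\|^2_{L^2(0,T_0;H^1(\Omega))}&\le C\eta.\label{eq:Main3}
\end{align}
\end{subequations}
Moreover, $\|c^\eps(t)-\chi(t)\|_{L^1(\Omega)}\ge\eps/C$ for all $t\in[0,T_0]$.
\end{thm}

Thus convergence holds on all of $[0,T_0]$ whenever the initial phases and
energies converge (and the initial velocities, in the inertial case). If
$\eta=O(\eps)$, the error of the phase is exactly of order $\eps$.

To compare with \cite[Theorem 1.1]{AM1}, let $\theta_0'=\sqrt{2f(\theta_0)}$,
$\theta_0(0)=0$. With the signed distance $d$ and the cut-off function $\zeta$ of
Subsection \ref{sec:geo}, taken at $t=0$, put
\begin{equation}\label{eq:profile}
\bar c^{\,\eps}=\zeta(d)\,\theta_0(d/\eps)+(1-\zeta(d))\chi(0).
\end{equation}
Then $E^\eps(\bar c^{\,\eps})=2\sigma|\Gamma_0|+O(\eps)$, and the $L^1$-norms of
$\bar c^{\,\eps}-\chi(0)$, $\eps\nabla\bar c^{\,\eps}$ and $f'(\bar c^{\,\eps})$ are $O(\eps)$.
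In the Stokes case Taylor's formula therefore gives
\[
c_0^\eps=\bar c^{\,\eps}+\psi^\eps,\quad
\|\psi^\eps\|_{L^\infty}+\eps\|\nabla\psi^\eps\|_{L^\infty}\le C\eps^M,\quad M>\tfrac12
\quad\Longrightarrow\quad\eta\le C\eps^{\min\{1,2M-1\}}.
\]
All initial values admitted in \cite{AM1} are of this form with $M=1$. Hence
Theorem \ref{Main} removes the restriction to short times and to prepared data,
and extends the limit to all dimensions, to the conditions (N), to inertia and to
unequal material constants. It compares the solution with the limit itself.
It does not reproduce the estimates of order $\eps^{M-1/2}$ against the
expansions of \cite{AM1}, which do not hold for general data.

Since only phase and energy enter \eqref{eq:eta}, the estimate can be restarted
after certain singularities.

\begin{cor}\label{cor:sing}
Consider the Stokes case, and let $0=t_0<t_1<\dots<t_k\le\infty$. Let $\chi$ be a
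smooth solution as in Assumption \ref{ass} on every compact subinterval of each
$[t_j,t_{j+1})$, except that $\Gamma_t=\emptyset$ and $\chi$ constant is allowed on the
last interval. Suppose that $t\mapsto\chi(t)\in L^1(\Omega)$ and $t\mapsto|\Gamma_t|$
are continuous on $[0,t_k)$. Then weak solutions on $[0,t_k)$ with $\eta\to0$
satisfy $c^\eps\to\chi$ in $C([0,T];L^1(\Omega))$ for every $T<t_k$. If the last
interface is empty, the convergence is uniform on $[0,t_k)$.
\end{cor}

The hypothesis describes components which shrink to points while the others stay
smooth. For example, under (D) a ball concentric with a ball $\Omega$ vanishes in
finite time, and the corollary gives convergence on $[0,\infty)$ without any symmetry of
$c_0^\eps$. One may ask whether a bound on the initial energies would be enough in
place of their convergence. Under (N) it is not.

\begin{prop}\label{prop:counter}
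Let $N\in\{2,3\}$, $\Omega=B_1(0)$, $\rho\equiv0$, $\nu\equiv b\equiv1$ and
$f(s)=\frac14(1-s^2)^2$, with {\rm(N)}. Let $\chi_0$ be the stationary solution of
\eqref{eq:limit} with $\Omega^+=B_{1/2}(0)$. There are $\eps_n\to0$ and smooth
solutions with bounded energies such that $c^{\eps_n}(0)\to\chi_0$ in $L^1(\Omega)$,
but $c^{\eps_n}(t)$ converges to a limit different from $\chi_0$ for all small $t>0$.
\end{prop}

The estimate of the phase follows the strategy of \cite{Dong}. We take from there the
use of a height function obtained by integration along normals, and the idea of
testing \eqref{eq:CH1} with harmonic functions whose traces approximately solve a
backward equation of third order. Duality bounds for the excess mass appear
earlier in \cite{OSW}. We give full proofs, since we need general coefficients
and a stronger norm. The new difficulty is the coupling. The energy controls the
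error of the velocity only to order $\eta^{1/2}$, and this error transports the
interface, so that a linear estimate cannot be closed with it. We improve it to order
$\eta$ by means of an adjoint two-phase Stokes problem, coupled to a transmission
problem which removes the relative mass flux. In the capillary term this requires
slightly more regularity of the height than $L^1$, and we gain this regularity in
the same duality argument which controls the phase.

Section \ref{sec:prelim} contains the notion of solution, the linear theory and
the relative energy. In Section \ref{sec:proof} we estimate in turn the errors in
the energy, the velocity and the phase, and then prove Corollary \ref{cor:sing}
and Proposition \ref{prop:counter}.

\section{Preliminaries}\label{sec:prelim}

Integrals without a domain are taken over $\Omega$, and $\|\cdot\|_r$ is the
$L^r$-norm on $\Omega$ or on $\Gamma=\Gamma_t$. Constants $C$ depend only on the
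data listed in Theorem \ref{Main}. We fix
\[
\gamma=\frac1{20N},\qquad\beta=\frac\gamma2=\frac Nq .
\]

\subsection{Weak Solutions}

Let $Q=H^1_0(\Omega)$ and $X=\{\Phi\in H^1(\Omega)^N:\Div\Phi=0\}$ in case (D). Let
$Q=H^1(\Omega)$ and $X=\{\Phi\in H^1_0(\Omega)^N:\Div\Phi=0\}$ in case (N). We set
\[
a_c(\Phi,\Psi)=\int2\nu(c)D_s\Phi:D_s\Psi+\alpha_0\int_{\partial\Omega}\Phi\cdot\Psi,\qquad
L^\eps=\rho(c^\eps)\partial_t+\bj^\eps\cdot\nabla,\qquad L=\rho(\chi)\partial_t+\bj\cdot\nabla .
\]
By Korn's inequality $a_c$ is coercive on $X$, uniformly in $c$. In the Stokes case
$L^\eps=L=0$.

\begin{defn}\label{def:weak}
A \emph{weak solution} consists of $\bv^\eps\in L^2(0,T_0;X)$, $\mu^\eps\in L^2(0,T_0;Q)$ and
an $I$-valued $c^\eps\in C([0,T_0];L^2)\cap L^\infty(0,T_0;H^1)\cap L^2(0,T_0;H^2)$ with
$f'(c^\eps)\in L^2(0,T_0;L^2)$ and $c^\eps(0)=c_0^\eps$. In the inertial case $\bv^\eps$ is
weakly continuous in $L^2$ with $\bv^\eps(0)=\bv^\eps_0$. We require \eqref{eq:CH2}
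almost everywhere,
\begin{align}
\ddt\int c^\eps\vartheta&=\int c^\eps\partial_t\vartheta
+(c^\eps\bv^\eps-b(c^\eps)\nabla\mu^\eps)\cdot\nabla\vartheta,\label{eq:w1}\\
\ddt\int\rho(c^\eps)\bv^\eps\cdot\Phi&=\int\bv^\eps\cdot L^\eps\Phi
-a_{c^\eps}(\bv^\eps,\Phi)-\int c^\eps\nabla\mu^\eps\cdot\Phi\label{eq:w2}
\end{align}
in integrated form for all smooth $\vartheta,\Phi$ with values in $Q$ and $X$, and, for all $t$,
\begin{equation}\label{eq:w3}
\begin{split}
E^\eps(c^\eps(t))+\frac12\int\rho(c^\eps)|\bv^\eps|^2(t)\le\widehat E(t):={}&
E_0+\frac12\int\rho(c_0^\eps)|\bv_0^\eps|^2\\
&-\int_0^t\Big(a_{c^\eps}(\bv^\eps,\bv^\eps)+\int b(c^\eps)|\nabla\mu^\eps|^2\Big)dt',
\end{split}
\end{equation}
where $E_0=E^\eps(c_0^\eps)$.
\end{defn}

Smooth solutions, such as those in \cite{AM1}, are weak solutions. For the
inertial case with $N\le3$ and logarithmic potential, existence is proved in
\cite{ADG}. By density, \eqref{eq:w1} and \eqref{eq:w2} hold for test functions in
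$H^1(0,T_0;L^2)\cap L^4(0,T_0;W^{1,2N})$; for the convective term in \eqref{eq:w2} note that
$\bv^\eps\in L^4(0,T_0;L^{2N/(N-1)})$ in the inertial case. In the Stokes case
\eqref{eq:w2} holds at almost every fixed time for all $\Phi\in X\cap W^{1,2N}$.
Equations \eqref{eq:w1} and \eqref{eq:CH2} imply
\begin{gather}
\ddt\int\rho(c^\eps)\vartheta=\int L^\eps\vartheta,\label{eq:cont}\\
\int\Big(\Big(\frac\eps2|\nabla c^\eps|^2+\frac{f(c^\eps)}\eps\Big)\mathbf I
-\eps\nabla c^\eps\otimes\nabla c^\eps\Big):\nabla\mathbf Y
=\int c^\eps\Div(\mu^\eps\mathbf Y)\label{eq:stress}
\end{gather}
for almost every $t$ and all $\mathbf Y\in C^1_c(\Omega)^N$.

For the smooth solution and $\varphi\in Q$, $\Phi\in X$, integration by parts gives
\begin{gather}
\int\chi\nabla\varphi\cdot\Phi=-2\int_\Gamma\varphi\,\Phi\cdot\bn,\qquad
\int(b(\chi)\nabla\mu-\chi\bv)\cdot\nabla\varphi=2\int_\Gamma V\varphi,\label{eq:s1}\\
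\int L\bv\cdot\Phi+a_\chi(\bv,\Phi)=-\int\chi\nabla\mu\cdot\Phi,\qquad
\ddt\,2\sigma|\Gamma_t|=-2\int_\Gamma\mu V.\label{eq:s2}
\end{gather}
In particular $(\chi,\bv,\mu)$ satisfies \eqref{eq:w1}. The functions $\bv$ and
$\mu$ are Lipschitz in $(x,t)$, so they are admissible test functions.

\subsection{Stokes Equations in Two Phases}

We use two classical elliptic estimates, which are uniform in $t$; see
\cite{ADN}, \cite{PS} and \cite[Appendix]{KPW}. Let $k$ be positive and constant
in each phase. The solution with mean value zero of
$\int k\nabla\vartheta\cdot\nabla\varphi=\int\mathbf g\cdot\nabla\varphi$ for all smooth
$\varphi$ satisfies, for $1<r<\infty$,
\begin{equation}\label{eq:trans}
\|\vartheta\|_{W^{1,r}(\Omega)}\le C_r\|\mathbf g\|_r,\qquad
\|\vartheta\|_{W^{2,r}(\Omega\setminus\Gamma_t)}\le C_r\|\mathbf g\|_{W^{1,r}(\Omega\setminus\Gamma_t)}.
\end{equation}
The solution $\Phi\in X$ of $a_\chi(\Phi,\Psi)=\int\bF\cdot\Psi$ for all $\Psi\in X$ satisfies
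\begin{equation}\label{eq:statstokes}
\|\Phi\|_{W^{2,q}(\Omega\setminus\Gamma_t)}\le C\|\bF\|_q .
\end{equation}
The rest of this subsection concerns the inertial case. Let $\mathbb E$ be the
space of $X$-valued functions on a time interval with
$\Phi\in L^2(W^{2,q}(\Omega\setminus\Gamma_t))$ and $\partial_t\Phi\in L^2(L^q(\Omega))$.

\begin{thm}[{\cite[Theorem 2.8]{MS}, see also \cite[Section 2.2]{SSZ}}]\label{thm:MS}
Let $\Gamma$ and $\chi$ be frozen at one time. Let $\bF\in L^2(\R;L^q)$ and
$\mathbf h\in L^2(\R;W^{1,q}(\Omega\setminus\Gamma))\cap H^{1/2}(\R;L^q)$ vanish for $t<0$. Then
\[
\rho(\chi)\partial_t\Phi-\nu(\chi)\Delta\Phi+\nabla\pi=\bF\ \text{ in }\Omega\setminus\Gamma,\qquad
[2\nu(\chi)D_s\Phi-\pi\mathbf I]\bn=[\mathbf h]\ \text{ on }\Gamma,\qquad\Phi(0)=0
\]
has a unique solution $\Phi\in\mathbb E$ on $(0,1)$, and its norm is bounded by a constant times
the norms of the data.
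\end{thm}

The hypothesis of \cite{MS} on the weak transmission problem is the first estimate
in \eqref{eq:trans}. We need a version for the moving interface.

\begin{lem}\label{lem:adj}
Let $\mathcal B(t)\colon W^{1,q}(\Omega)^N\to L^q(\Omega)^N$ be linear, uniformly bounded and strongly measurable
in $t$. For $T\le T_0$ and $\bF\in L^2(0,T;L^q)$ there is $\Phi\in\mathbb E$ with $\Phi(T)=0$,
\[
\int(-\rho(\chi)\partial_t\Phi+\mathcal B\Phi)\cdot\Psi+a_\chi(\Phi,\Psi)=\int\bF\cdot\Psi
\qquad\text{for all }\Psi\in X\text{ and a.e. }t,
\]
and $\|\Phi\|_{\mathbb E}+\|\Phi(0)\|_\infty\le C\|\bF\|_{L^2(0,T;L^q)}$. The constant does not depend on $T$.
\end{lem}

\begin{proof}
We reverse time and fix $t_*$. Let $\Xi_t$ be a smooth family of diffeomorphisms of
$\overline\Omega$, equal to the identity near $\partial\Omega$ and for $t=t_*$, with
$\Xi_t(\Gamma_{t_*})=\Gamma_t$. The Piola transform
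$\Phi\circ\Xi_t=(\det D\Xi_t)^{-1}D\Xi_t\,\tilde\Phi$ preserves $X$. Applied to $\Phi$ and
$\Psi$, it turns the equation into
\[
\int\rho(\chi(t_*))\partial_t\tilde\Phi\cdot\tilde\Psi+a_{\chi(t_*)}(\tilde\Phi,\tilde\Psi)
=\int(\tilde\bF+B_0\partial_t\tilde\Phi+\tilde{\mathcal B}\tilde\Phi)\cdot\tilde\Psi
+\int B_1(\tilde\Phi,\nabla\tilde\Phi):\nabla\tilde\Psi .
\]
Here $\tilde{\mathcal B}$ is of the same type as $\mathcal B$. The linear maps $B_0,B_1$ have
coefficients which are smooth in each closed phase and vanish at $t=t_*$. The
last integral corresponds to a bulk force $-\Div B_1$ and to $\mathbf h=B_1\bn$,
with $\bn$ extended smoothly.

Consider an interval in $(t_*-\tau,t_*+\tau)$ and $\tilde\Phi\in\mathbb E$ with initial value zero.
Extend $\tilde\Phi$ to $\R$ by even reflection at the right end point and by zero, and
extend the coefficients as constants in $t$. By the mixed derivative theorem,
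$\tilde\Phi$ and $\nabla\tilde\Phi$ are bounded in $H^{1/2}(\R;L^q)$ by $C\|\tilde\Phi\|_{\mathbb E}$.
Multiplication by a coefficient of $B_1$ has norm $O(\tau)$ on $L^2(\R;L^q)$ and $O(1)$
on $H^1(\R;L^q)$, hence $O(\tau^{1/2})$ on $H^{1/2}(\R;L^q)$. Also
$\|\tilde\Phi\|_{L^2(W^{1,q})}\le C\tau^{1/2}\|\tilde\Phi\|_{\mathbb E}$ by interpolation. So all
perturbations are bounded by $C\tau^{1/2}\|\tilde\Phi\|_{\mathbb E}$ in the norms of
Theorem \ref{thm:MS}, and for small $\tau$ a Neumann series gives a unique solution.
By compactness of $[0,T_0]$ there is $\tau>0$ such that the problem with initial
value zero is uniquely solvable, with a uniform bound, on all intervals of length at most $\tau$.

Suppose that $\Phi$ is known up to time $t_1$. Let $\theta(t)$ be smooth, equal to $0$ for
$t\le t_1-\tau/2$ and to $1$ for $t\ge t_1-\tau/4$. The solution on
$(t_1-\tau/2,t_1+\tau/2)$ with right-hand side $\theta\bF+\rho(\chi)\theta'\Phi$ equals
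$\theta\Phi$ before $t_1$, and therefore continues $\Phi$. Finitely many steps give the
bound in $\mathbb E$. Finally, the time traces of $\mathbb E$ lie in $B^1_{q,2}\subset L^\infty$ in each phase.
\end{proof}

\subsection{Differential-Geometric Background}\label{sec:geo}

Let $d=\chi\operatorname{dist}(\cdot,\Gamma_t)$. Choose $\delta\in(0,\frac14)$ such that
$x=s+r\bn(s)$ with $s\in\Gamma_t$, $|r|<3\delta$ defines coordinates on a subset of
$\Omega$ for all $t$. Then $d=r$, $dx=J(s,r)\,dr\,ds$ with $J(s,0)=1$, and $\Delta d=-H$
on $\Gamma_t$. We extend $\bn$ by $\nabla d$ and write
$\nabla^\Gamma=\nabla-\bn\partial_r$. The gradient in $s$ at fixed $r$ is denoted by $\nabla_\Gamma$; it
equals $(\mathbf I+O(|r|))\nabla^\Gamma$. Let $0\le\zeta\le1$ be smooth, equal to $1$ on
$[-\delta,\delta]$ and supported in $(-2\delta,2\delta)$.

For a smooth function $F$ on $\Gamma_t$ let $\cH F\in Q$ be its harmonic extension to
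$\Omega\setminus\Gamma_t$, with zero Dirichlet or Neumann data on $\partial\Omega$ in case (D)
or (N), respectively. Let $\Lambda F=-[b(\chi)\bn\cdot\nabla\cH F]$, so that
$\int b(\chi)\nabla\cH F\cdot\nabla\varphi=\int_\Gamma\varphi\Lambda F$ for $\varphi\in Q$. The maximum
principle, Schauder estimates and $H^2$-regularity of the dual problem give
\begin{equation}\label{eq:H}
\|\cH F\|_\infty\le\|F\|_\infty,\qquad\|\cH F\|_{W^{1,\infty}}\le C\|F\|_{C^{1+\beta}},\qquad
\|\cH F\|_2\le C\|F\|_{H^{-1/2}}.
\end{equation}
With $A=(-\Delta_{\Gamma})^{1/2}$, the difference $\Lambda-(b(1)+b(-1))A$ is a
pseudodifferential operator of order zero \cite[Chapter 7, \S11]{T2}. After
transport to a fixed surface, $\Lambda\colon C^{k+1+\beta}\to C^{k+\beta}$ is Lipschitz in $t$
for $k\ge0$, again by Schauder estimates.

Let $\cX_0=L^\infty(\Gamma)$ and $\cX_\beta=B^{-\beta}_{\infty,\infty}(\Gamma)$. For $\alpha\in\{0,\beta\}$ we define
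\[
|h|_\alpha=\sup\Big\{\int_\Gamma hG:\ G\in C^\infty(\Gamma),\ \|G\|_{\cX_\alpha}\le1\Big\}.
\]
Then $|h|_0=\|h\|_1$ and $|h|_\beta\le C\|h\|_{W^{1,1}}$. Since $\Delta_\Gamma$ maps $C^{2-\beta}$ to $\cX_\beta$,
\begin{equation}\label{eq:frac}
\Big|\int_\Gamma\nabla_\Gamma h\cdot\nabla_\Gamma g\Big|\le C|h|_\beta\|g\|_{C^{2-\beta}} .
\end{equation}

\begin{lem}\label{lem:smooth}
Let $S_\ell=\exp(-\ell^3A^3)$ with $0<\ell\le C$. For $\alpha\in\{0,\beta\}$, $\|G\|_{\cX_\alpha}\le1$ and $k\in[0,5]$,
\[
\|S_\ell G\|_{C^k}\le C\ell^{-k-\alpha},\qquad
\Big|\int_\Gamma h\,(G-S_\ell G)\Big|\le C\ell^{1-\alpha}\|h\|_{W^{1,1}} .
\]
\end{lem}

\begin{proof}
Let $\Pi_j=\varphi_j(A)$, $j\ge0$, be a smooth dyadic decomposition of the identity. Bounded
sets of symbols in $S^a_{1,0}(\R)$, applied to $A$, give bounded sets of
pseudodifferential operators of order $a$ \cite[Chapter XII]{T1}. Hence, if
$|\psi^{(i)}|\le C_iM_j2^{-ij}$ on the support of $\varphi_j$ for all $i$, then
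\[
\|\psi(A)\Pi_jG\|_{C^k}\le CM_j2^{j(k+\alpha)},\qquad
\Big|\int_\Gamma h\,\psi(A)\Pi_jG\Big|\le CM_j2^{j(\alpha-1)}\|h\|_{W^{1,1}}.
\]
For $S_\ell$ we can take $M_j=(1+2^j\ell)^{-7}$, and for $1-S_\ell$ we can take
$M_j=\min\{1,(2^j\ell)^3\}$. Summation over $j$ gives the assertions unless $k=\alpha=0$. In
that case write $S_\ell\Pi_j=\Pi_j-(1-S_\ell)\Pi_j$ for $2^j\ell\le1$, and use that the partial
sums of the $\Pi_j$ are uniformly bounded on $L^\infty$ \cite[Corollary 2.2]{BGT}.
\end{proof}

\subsection{The Relative Energy}\label{sec:rel}

We fix $t$ and a function $c\in H^1(\Omega)$ with $E^\eps(c)\le C_0$, where $\eps\le1$. Let
$\omega=\sqrt{2f}$ on $[-1,1]$ and $\omega=0$ elsewhere, and set
\[
Z(s)=-1+\frac1\sigma\int_{-1}^s\omega,\qquad z=Z(c)\in[-1,1],\qquad
\xi=\zeta(d)(1-d^2)\nabla d,\qquad\ka=\eps\nabla c-\omega(c)\xi .
\]
With $e=\frac\eps2|\nabla c|^2+\frac1\eps f(c)$, the relative energy density of \cite{FLS} is
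\begin{equation}\label{eq:fe}
\fe:=e-\sigma\xi\cdot\nabla z=\frac1{2\eps}\big(|\ka|^2+2f(c)-\omega(c)^2|\xi|^2\big)\ge0 .
\end{equation}
We write
\[
R=c-\chi,\qquad m=\|R\|_1,\qquad\cE=\int\fe,\qquad y=\eps+m+\cE .
\]
Since $Z$ is Lipschitz and $Z(\pm1)=\pm1$, we have $|z-\chi|\le C|R|$. The bounds on
$f$ near its wells give $1-z^2\le Cf(c)$, and $|s-Z(s)|\le C\omega(s)$ on $[-1,1]$.

\begin{lem}\label{lem:rel}
We have
\begin{gather}
|\ka|^2+\big(1-|\xi|^2+1_{\{|c|\ge1\}}\big)f(c)\le C\eps\fe,\qquad\sigma|\nabla z|\le e,\qquad d^2e\le C\fe,\label{eq:r1}\\
|\nabla z|-\partial_rz\le C\fe,\qquad|\nabla^\Gamma z|^2\le C|\nabla z|\fe\qquad\text{for }|d|<2\delta,\label{eq:r2}\\
\big|\cE-E^\eps(c)+2\sigma|\Gamma|\big|\le Cm,\qquad\|R\|_2^2\le C(m+\eps),\qquad\|c-z\|_1\le C\sqrt{\eps y}.\label{eq:r3}
\end{gather}
Moreover, every Lipschitz function $\Theta$ satisfies
\begin{equation}\label{eq:r4}
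\Big|\int(c-z)\Theta\Big|\le C\Big(\sqrt{\eps\cE}\,\|\Theta\|_2+\eps\Big|\int_\Gamma\Theta\Big|
+\eps m\|\Theta\|_{W^{1,\infty}}\Big).
\end{equation}
\end{lem}

\begin{proof}
The estimates \eqref{eq:r1} follow from \eqref{eq:fe}, Young's inequality and
$d^2\le C(1-|\xi|^2)$. For \eqref{eq:r2} note that
$|\nabla z|-\partial_rz\le2(|\nabla z|-\xi\cdot\nabla z)\le2\fe/\sigma$ and
$|\nabla^\Gamma z|^2\le2|\nabla z|(|\nabla z|-\partial_rz)$. Integration by parts gives
$\cE=E^\eps(c)-2\sigma|\Gamma|+\sigma\int(z-\chi)\Div\xi$. Also $R^2\le C(|R|+f(c))$. This
proves the first two estimates in \eqref{eq:r3}.

Let $W'=(s-Z(s))/\omega(s)$ on $(-1,1)$ and $W'=0$ elsewhere. Then $W$ is bounded and
Lipschitz, and $c-z=\eps\xi\cdot\nabla W(c)+\varrho$ with
\[
\varrho=(c-z)(1-|\xi|^2)-W'(c)\,\xi\cdot\ka\ \text{ if }|c|<1,\qquad\varrho=c-z\ \text{ if }|c|\ge1 .
\]
By \eqref{eq:r1}, $\|\varrho\|_2^2\le C\eps\cE$. Furthermore
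\[
\int\Theta\,\xi\cdot\nabla W(c)=(W(1)-W(-1))\int_\Gamma\Theta-\int(W(c)-W(\chi))\Div(\Theta\xi),
\]
which gives \eqref{eq:r4}. The same computation with $|s-Z(s)|$ in place of $s-Z(s)$ and $\Theta=1$
gives $\|c-z\|_1\le C(\eps+\sqrt{\eps\cE})$.
\end{proof}

\section{Proof of Theorem \ref{Main}}\label{sec:proof}

We assume $\eta\le1$, so that $E^\eps(c^\eps(t))\le C_0$ for all $t$ by \eqref{eq:w3}. We write
$c=c^\eps$, use the notation of Subsection \ref{sec:rel} at each time, and put
\[
\bu=\bv^\eps-\bv,\qquad w=\mu^\eps-\mu,\qquad\cD=\|\bu\|_{H^1}^2+\|\nabla w\|_2^2 .
\]
The proof uses nothing about $E_0$ except \eqref{eq:w3}. It therefore remains valid
if $E_0$ is any number for which \eqref{eq:w3} holds, provided that $E_0$ replaces
$E^\eps(c_0^\eps)$ in \eqref{eq:eta}.

\subsection{Auxiliary Results}

The diffuse interface need not be a graph over $\Gamma$. We use instead the height function
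\[
h(s)=\int_{-2\delta}^{2\delta}\zeta(r)\,(z-\chi)(s+r\bn(s))\,dr,\qquad s\in\Gamma .
\]

\begin{lem}\label{lem:height}
Let $y\le1$. Then $\|h\|_{W^{1,1}}\le C\sqrt y$, and for all smooth $F$
\begin{gather}
m\le C\big(\|h\|_1+\sqrt{\eps y}+y^{1+\gamma}\big),\label{eq:h1}\\
\Big|\int R\,\cH F-\int_\Gamma hF\Big|\le C\big(y^{1+\gamma}\|F\|_\infty
+\sqrt{\eps y}\,\|F\|_{H^{-1/2}}+y^2\|F\|_{C^{1+\beta}}\big).\label{eq:h2}
\end{gather}
\end{lem}

\begin{proof}
The first assertion follows from \eqref{eq:r2} and the Cauchy--Schwarz inequality. Let
$\tau=\frac\delta2y^{1/(5N)}$.

\emph{Step 1: the region $|d|>\tau$.} By \eqref{eq:r1}, the function
$(1-\zeta(2\delta d/\tau))(z-\chi)$ has $W^{1,1}$-norm at most $C\tau^{-2}y$. By Sobolev's
inequality, the set $\{|d|>\tau,\ |z-\chi|\ge1\}$ has measure at most
$C(\tau^{-2}y)^{N/(N-1)}$. Where $|z-\chi|<1$ we have
$|z-\chi|\le1-z^2\le Cf(c)\le C\eps\fe/d^2$. Hence
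\begin{equation}\label{eq:far}
\int_{\{|d|>\tau\}}|z-\chi|\le C\tau^{-4}y^{1+1/N}\le C\tau y .
\end{equation}

\emph{Step 2: proof of \eqref{eq:h1}.} On each normal line let
\[
P_-=\int_{-\tau}^0(1+z)\,dr,\qquad P_+=\int_0^\tau(1-z)\,dr,\qquad
P_0=\int_{-\tau}^\tau(\partial_rz)_-\,dr .
\]
By \eqref{eq:far}, $\|h-(P_--P_+)\|_1\le C\tau y$. By \eqref{eq:r2}, the set $\{P_0\ge1\}$ has area at most
$Cy$. On a line with $P_0<1$ we have either $z\le\frac12$ on $(-\tau,0)$ or
$z\ge-\frac12$ on $(0,\tau)$, and so $\min\{P_-,P_+\}\le2\int_{-\tau}^\tau(1-z^2)\,dr$. Since
$\int(1-z^2)\le C\eps$, it follows that $\|\min\{P_-,P_+\}\|_1\le C(\tau y+\eps)$. Now
$P_-+P_+=|P_--P_+|+2\min\{P_-,P_+\}$ and \eqref{eq:far} give
$\|z-\chi\|_1\le C(\|h\|_1+\tau y+\eps)$. Together with \eqref{eq:r3} this proves \eqref{eq:h1}.

\emph{Step 3: proof of \eqref{eq:h2}.} Let $\Theta=\cH F$. By \eqref{eq:r4} and \eqref{eq:H},
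$\int(c-z)\Theta$ is bounded by the last two terms in \eqref{eq:h2}. It remains to
compare $\int(z-\chi)\Theta$ with $\int_\Gamma hF$, and we may assume $\|F\|_\infty=1$. Let
$\zeta_\tau(r)=\zeta(\delta r/\tau)$. By \eqref{eq:far}, the difference equals
\[
\int_\Gamma\int\zeta_\tau\,(z-\chi)(J\Theta-F)\,dr\,ds+O(\tau y).
\]
For $r\ne0$ we have $\partial_r(J\partial_r\Theta)+\Div_\Gamma(\mathbf A\nabla_\Gamma\Theta)=0$ with a smooth tensor $\mathbf A$,
and $|\nabla\Theta|\le C/|r|$ by interior estimates. Thus for $0<r<\delta$
\[
\partial_r(J\Theta)=\Theta\,\partial_rJ+(J\partial_r\Theta)|_{r=\delta}
+\Div_\Gamma\int_r^\delta\mathbf A\nabla_\Gamma\Theta\,dr',
\]
where the last integral is $O(\log(\delta/r))$. We integrate from $0$ to $r$ and argue in the
same way for $r<0$. This gives
\[
J\Theta-F=a_0+\Div_\Gamma\mathbf a_1,\qquad|a_0|\le C|r|,\qquad|\mathbf a_1|\le C|r|^{3/4}.
\]
The term $a_0$ contributes $O(\tau m)$. In the other term we integrate by parts in $s$.
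By \eqref{eq:r2} it is at most
\[
C\int_\Gamma\int\zeta_\tau|r|^{3/4}|\nabla^\Gamma z|\,dr\,ds
\le C\sqrt{\cE}\,\Big(\int_\Gamma\int\zeta_\tau|r|^{3/2}(\partial_rz+C\fe)\,dr\,ds\Big)^{1/2}.
\]
The weight vanishes at $r=0$, so that
$\int\zeta_\tau|r|^{3/2}\partial_rz\,dr=-\int\partial_r(\zeta_\tau|r|^{3/2})(z-\chi)\,dr$. The double
integral is therefore at most $C\tau^{1/2}y$, and the total error is at most
$C\tau^{1/4}y\le Cy^{1+\gamma}$.
\end{proof}

The next lemma is a linearized Gibbs--Thomson law.

\begin{lem}\label{lem:GT}
There is $m_0\in(0,1)$ such that at almost every time with $m+\eps\le m_0$ we have
$\|w\|_{H^1}\le C(\|\nabla w\|_2+y)$ and, for all $g\in C^1(\Gamma)$,
\begin{equation}\label{eq:GT}
\Big|\int_\Gamma wg-\frac\sigma2\int_\Gamma\nabla_\Gamma h\cdot\nabla_\Gamma g\Big|
\le C\big(y\|g\|_{C^1}+\sqrt{y}\,\|\nabla w\|_2\|g\|_\infty\big).
\end{equation}
\end{lem}

\begin{proof}
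Extend $g$ constantly along normals and use $\mathbf Y=\zeta(d)g\nabla d$ in
\eqref{eq:stress}. The integrand on the left is
\[
\zeta'g\,(e-\eps|\partial_rc|^2)+\zeta g\,(e\Delta d-\eps\nabla c\cdot\nabla^2d\,\nabla c)
-\zeta\eps\,\partial_rc\,\nabla c\cdot\nabla g .
\]
Where $\zeta'\ne0$ we have $e\le C\fe$. We also have $\nabla^2d\,\bn=0$,
$\eps\nabla^\Gamma c=\ka-(\ka\cdot\bn)\bn$ and $\eps\partial_rc=\omega(c)|\xi|+\ka\cdot\bn$. By
\eqref{eq:fe} and \eqref{eq:r1} the integrand therefore equals
\[
\sigma\zeta g\,\Delta d\;\xi\cdot\nabla z-\sigma\zeta|\xi|\nabla^\Gamma z\cdot\nabla g+O(\fe\|g\|_{C^1}).
\]
In the first term we integrate by parts and replace $z$ by $\chi$. Its integral is
$2\sigma\int_\Gamma g\Delta d+O(m\|g\|_{C^1})$, and $\sigma\Delta d=-\mu$ on $\Gamma$. In the
second term we pass to the coordinates $(s,r)$. Since $|d||\nabla^\Gamma z|\le C\fe$ by
\eqref{eq:r1} and \eqref{eq:r2}, its integral is
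$-\sigma\int_\Gamma\nabla_\Gamma h\cdot\nabla_\Gamma g+O(\cE\|g\|_{C^1})$.

The right-hand side of \eqref{eq:stress} equals
$-2\int_\Gamma\mu^\eps g+\int Rg\Div(\mu^\eps\zeta\nabla d)$. The last integral is at most
$C(m+\|R\|_2\|w\|_{H^1})\|g\|_\infty$. Hence the left-hand side of \eqref{eq:GT} is at most
\[
C\big(y\|g\|_{C^1}+\sqrt{m+\eps}\,\|w\|_{H^1}\|g\|_\infty\big).
\]
Take $g=1$ and use $\|w\|_{H^1}\le C(\|\nabla w\|_2+|\int_\Gamma w|)$. For small $m_0$ this gives
the bound for $\|w\|_{H^1}$, and then \eqref{eq:GT}.
\end{proof}

We now derive the equations for the errors. Let
\[
\bk=R\bv^\eps-(b(c)-b(\chi))\nabla\mu^\eps,\qquad
\mathcal R(\Phi)=\int2(\nu(c)-\nu(\chi))D_s\bv^\eps:D_s\Phi+R\nabla\mu^\eps\cdot\Phi .
\]
Inserting $\bv^\eps=\bv+\bu$, $\mu^\eps=\mu+w$ and using \eqref{eq:r3}, we find
\begin{equation}\label{eq:rem}
\|\bk\|_1\le C(y+\sqrt{y\cD}),\qquad|\mathcal R(\Phi)|\le C(y+\sqrt{y\cD})\|\Phi\|_{W^{1,\infty}} .
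\end{equation}
Moreover, in the inertial case
\begin{equation}\label{eq:flux}
\bj^\eps-\bj=\rho(\chi)\bu+\rho'(\bk-b(\chi)\nabla w),\qquad
|\bj^\eps-\bj|\le C(|R|+|\bu|+|\nabla w|).
\end{equation}
Subtract from \eqref{eq:w1} its counterpart for $\chi$. Subtract from \eqref{eq:w2} the
identity \eqref{eq:cont} with $\vartheta=\bv\cdot\Phi$, and use \eqref{eq:s1} and \eqref{eq:s2}. This gives
\begin{align}
\ddt\int R\vartheta&=\int R\partial_t\vartheta+(\chi\bu+\bk-b(\chi)\nabla w)\cdot\nabla\vartheta,\label{eq:E1}\\
\ddt\int\rho(c)\bu\cdot\Phi&=\int\big(\bu\cdot L^\eps\Phi-\Phi\cdot(L^\eps-L)\bv\big)
-a_\chi(\bu,\Phi)+2\int_\Gamma w\,\Phi\cdot\bn-\mathcal R(\Phi).\label{eq:E2}
\end{align}

\subsection{The Error in the Energy}

Let
\[
\cG=\widehat E-2\sigma|\Gamma_t|-\int\rho(c)\Big(\bv^\eps\cdot\bv-\frac12|\bv|^2\Big)-\int R\mu .
\]
By \eqref{eq:w3}, \eqref{eq:r3} and \eqref{eq:eta},
\begin{equation}\label{eq:G}
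\cE+\frac12\int\rho(c)|\bu|^2\le\cG+Cm,\qquad\cG(0)\le C\eta .
\end{equation}

\begin{prop}\label{prop:energy}
If $m+\eps\le m_0$ on $[0,T]$, then
\[
\sup_{[0,T]}\Big(y+\cG+\int\rho(c)|\bu|^2\Big)+\int_0^T\cD\,dt\le C\Big(\eta+\sup_{[0,T]}m\Big).
\]
\end{prop}

\begin{proof}
We use \eqref{eq:w2} with $\Phi=\bv$, \eqref{eq:cont} with $\vartheta=\frac12|\bv|^2$,
\eqref{eq:E1} with $\vartheta=\mu$, and \eqref{eq:s2} with $\Phi=\bu$. They show that $\cG$ is absolutely
continuous. The terms $\pm\int\chi\bu\cdot\nabla\mu$ cancel, and we obtain
\begin{align*}
\cG'={}&-a_c(\bv^\eps,\bu)+a_\chi(\bv,\bu)-\int\bu\cdot(L^\eps-L)\bv
-\int b(c)\nabla\mu^\eps\cdot\nabla w\\
&+2\int_\Gamma\mu V-\int b(\chi)|\nabla\mu|^2+\int c\nabla\mu^\eps\cdot\bv
-\int R(\partial_t\mu+\bv^\eps\cdot\nabla\mu).
\end{align*}
The second identity in \eqref{eq:s1}, with $\varphi=\mu$ and $\varphi=w$, turns this into
\begin{align*}
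\cG'+a_c(\bu,\bu)+\int b(c)|\nabla w|^2={}&-2\int_\Gamma Vw-\int\bu\cdot(L^\eps-L)\bv
+\int R(\bv\cdot\nabla w-\bu\cdot\nabla\mu-\partial_t\mu)\\
&-\int2(\nu(c)-\nu(\chi))D_s\bv:D_s\bu-\int(b(c)-b(\chi))\nabla\mu\cdot\nabla w .
\end{align*}
Lemma \ref{lem:GT} with $g=V$ and $\|h\|_1\le Cm$ give
$|\int_\Gamma Vw|\le C(y+\sqrt{y\cD})$. The last three integrals obey the same bound. The
term with $L^\eps-L$ occurs only in the inertial case, where by \eqref{eq:flux} it is at most
$C\|\bu\|_2(\sqrt y+\sqrt\cD)$. By Korn's and Young's inequalities and \eqref{eq:G},
\[
\cG'+\frac1C\cD\le C\Big(y+\int\rho(c)|\bu|^2\Big)\le C(\cG+Cm+\eps).
\]
Gronwall's inequality and \eqref{eq:G} give the claim.
\end{proof}

\subsection{The Error in the Velocity}

The quantity which we shall bound is
\[
\cY(T)=\eta+\sup_{0\le t\le T}\big(m(t)+t^{\beta/3}|h(t)|_\beta\big).
\]
It is finite, because the energy bounds $h$ in $W^{1,1}$, and it is nondecreasing. We
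put $\cY(T)=\eta$ for $T<0$. Proposition \ref{prop:energy} bounds $\bu$ by $\cY^{1/2}$. In a
weaker norm the bound is linear.

\begin{prop}\label{prop:vel}
If $m+\eps\le m_0$ on $[0,T]$, then $\|\bu\|_{L^2(0,T;L^{q'})}\le C\cY(T)$.
\end{prop}

\begin{proof}
Let $\|\bF\|_{L^2(0,T;L^q)}\le1$ and $\cY=\cY(T)$. We have to show that
$\int_0^T\int\bF\cdot\bu\le C\cY$. Both cases use the following bound for the capillary
term. If $\Phi\in X\cap W^{2,q}(\Omega\setminus\Gamma_t)$, then $\Phi\cdot\bn\in C^{2-\beta}(\Gamma_t)$ since
$\beta=N/q$. By \eqref{eq:GT}, \eqref{eq:frac}, \eqref{eq:rem} and Proposition \ref{prop:energy},
\begin{equation}\label{eq:cap}
\Big|\int_\Gamma w\,\Phi\cdot\bn\Big|+|\mathcal R(\Phi)|\le C\,U(t)\,\|\Phi\|_{W^{2,q}(\Omega\setminus\Gamma_t)},\qquad
U(t):=(1+t^{-\beta/3})\cY+\sqrt{\cY\cD(t)},
\end{equation}
and $\|U\|_{L^2(0,T)}\le C\cY$.

\emph{The Stokes case.} Let $\Phi(t)$ be the solution in \eqref{eq:statstokes} for $\bF(t)$. By
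\eqref{eq:E2},
\[
\int\bF\cdot\bu=a_\chi(\bu,\Phi)=2\int_\Gamma w\,\Phi\cdot\bn-\mathcal R(\Phi)\le CU\|\bF\|_q ,
\]
and we integrate in time.

\emph{The inertial case.} Let $(B\Phi)_i=\Phi\cdot\partial_i\bv$. By \eqref{eq:flux},
\[
\Phi\cdot(L^\eps-L)\bv=\rho'R\,\Phi\cdot\partial_t\bv+\big(\rho(\chi)\bu+\rho'\bk-\rho'b(\chi)\nabla w\big)\cdot B\Phi .
\]
The part containing $\nabla w$ is only of order $\cY^{1/2}$. To cancel it, let
$\mathcal K\Phi$ be the function with mean value zero which satisfies
\begin{equation}\label{eq:K}
\int b(\chi)(\nabla\mathcal K\Phi-\rho'B\Phi)\cdot\nabla\varphi=0\qquad\text{for all }\varphi\in H^1(\Omega).
\end{equation}
By \eqref{eq:trans}, the operator
$\mathcal B\Phi=-\bj\cdot\nabla\Phi+\rho(\chi)B\Phi-\chi\nabla\mathcal K\Phi$ is admissible in
Lemma \ref{lem:adj}. Let $\Phi$ be the solution given there. Put $\vartheta=\mathcal K\Phi$ and
$\mathcal N(t)=\|\Phi\|_{W^{2,q}(\Omega\setminus\Gamma_t)}+\|\partial_t\Phi\|_q$, so that
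$\|\mathcal N\|_{L^2(0,T)}\le C$.

By \eqref{eq:trans} and $q>N$ we have $\|\nabla\vartheta\|_\infty\le C\mathcal N$. We pull \eqref{eq:K} back by
the diffeomorphisms $\Xi_t$ and differentiate in time. The first estimate in
\eqref{eq:trans} then gives $\|\partial_t(\vartheta\circ\Xi_t)\|_{W^{1,q}}\le C\mathcal N$, and hence
$\|\partial_t\vartheta\|_\infty\le C\mathcal N$. Also $\vartheta(T)=0$ and $\|\vartheta(0)\|_\infty\le C$. By
interpolation both $\Phi$ and $\vartheta$ lie in $L^4(0,T;W^{1,q})$, so they are admissible test functions.

Add \eqref{eq:E1} and \eqref{eq:E2}. The bulk terms which are linear in $\nabla w$ cancel by
\eqref{eq:K}. The terms which are linear in $\bu$ are
\[
\int\bu\cdot\big(L\Phi-\rho(\chi)B\Phi+\chi\nabla\vartheta\big)-a_\chi(\bu,\Phi)=-\int\bF\cdot\bu .
\]
Therefore
\begin{align*}
\int\bF\cdot\bu+\ddt\int\big(\rho(c)\bu\cdot\Phi+R\vartheta\big)={}&
2\int_\Gamma w\,\Phi\cdot\bn-\mathcal R(\Phi)+\int\bu\cdot(L^\eps-L)\Phi\\
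&+\int R(\partial_t\vartheta-\rho'\Phi\cdot\partial_t\bv)+\int\bk\cdot(\nabla\vartheta-\rho'B\Phi).
\end{align*}
The last two integrals are at most $CU\mathcal N$ by \eqref{eq:rem}. By \eqref{eq:flux} and
$H^1\subset L^{2q/(q-2)}$,
\[
\Big|\int\bu\cdot(L^\eps-L)\Phi\Big|\le C\|\bu\|_{H^1}\|R\|_2\|\partial_t\Phi\|_q
+C\|\bu\|_2\big(\|R\|_2+\sqrt\cD\big)\|\nabla\Phi\|_\infty\le CU\mathcal N,
\]
because $\|\bu\|_2^2+\|R\|_2^2\le C\cY$. We integrate over $(0,T)$ and use \eqref{eq:cap}. The
boundary term at $t=T$ vanishes, and the one at $t=0$ is at most
$C(\|\bu(0)\|_1+m(0))\le C\eta$.
\end{proof}

\subsection{The Proof of the Main Result}

Let $K\ge2$ be a constant to be chosen, and let $T^*\le T_0$ be maximal such that
$m\le K\eta$ on $[0,T^*]$. Since $m$ is continuous and $m(0)\le\eta$, we have $T^*>0$. If
$\eta$ is small depending on $K$, then Propositions \ref{prop:energy} and
\ref{prop:vel} apply on $[0,T^*]$, and there
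\begin{equation}\label{eq:boot}
y(t)\le C\cY(t),\qquad y(t)\le CK\eta\le1 .
\end{equation}
Constants $C$ do not depend on $K$, while constants $C_K$ may.

\emph{Step 1: the test function.} Fix $T\in(0,T^*]$, $\alpha\in\{0,\beta\}$ and a smooth
$G$ on $\Gamma_T$ with $\|G\|_{\cX_\alpha}\le1$. Let $X_t\colon\Gamma_T\to\Gamma_t$ be the flow of
$V\bn$, and let $A$ and $S_\ell$ refer to $\Gamma_T$. We set
\[
\ell_0=\eta^{2/3},\qquad\lambda=\frac\sigma2(b(1)+b(-1)),\qquad\ell(t)^3=\ell_0^3+\lambda(T-t),
\]
\[
\phi(t)=(S_{\ell(t)}G)\circ X_t^{-1},\qquad\vartheta(t)=\cH\phi(t).
\]
The normal time derivative of $\phi$ is $\dot\phi=\lambda(A^3S_\ell G)\circ X_t^{-1}$. Lemma
\ref{lem:smooth} gives $\|\phi\|_{C^{k+\beta}}\le C\ell^{-k-2\beta}$ for $k\in[0,4]$. Hence
\begin{equation}\label{eq:phi}
\begin{gathered}
\|\nabla\vartheta\|_\infty+\|\Lambda\phi\|_\infty\le C\ell^{-1-2\beta},\qquad
\|\Lambda\phi\|_{C^1}\le C\ell^{-2-2\beta},\\
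\|\dot\phi\|_{H^{-1/2}}\le C\ell^{-5/2-2\beta},\qquad\|\dot\phi\|_\infty\le C\ell^{-3-2\beta},\qquad
\|\dot\phi\|_{C^{1+\beta}}\le C\ell^{-4-2\beta}.
\end{gathered}
\end{equation}
At time $T$ the operator $\lambda A^3+\frac\sigma2\Delta_\Gamma\Lambda$ has order two. Since $\Delta_\Gamma\Lambda$ is
Lipschitz in time and $T-t\le C\ell^3$,
\begin{equation}\label{eq:back}
\Big\|\dot\phi+\frac\sigma2\Delta_\Gamma\Lambda\phi\Big\|_\infty
\le C\big(\|\phi\|_{C^{2+\beta}}+(T-t)\|\phi\|_{C^{3+\beta}}\big)\le C\ell^{-2-2\beta}.
\end{equation}
The function $\vartheta$ is Lipschitz in $(x,t)$. In each phase $\partial_t\vartheta$ is harmonic,
satisfies the homogeneous condition on $\partial\Omega$, and has the trace
$\dot\phi-V\bn\cdot\nabla\vartheta$ on $\Gamma_t$. By the maximum principle,
\begin{equation}\label{eq:dt}
\|\partial_t\vartheta-\cH\dot\phi\|_\infty\le C\ell^{-1-2\beta}.
\end{equation}

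\emph{Step 2: the estimate of the height.} Equation \eqref{eq:E1} reads
\[
\ddt\int R\vartheta=\int R\,\partial_t\vartheta-\int_\Gamma w\Lambda\phi+\int(\chi\bu+\bk)\cdot\nabla\vartheta .
\]
To the first term we apply \eqref{eq:dt} and \eqref{eq:h2} with $F=\dot\phi$, and to the
second \eqref{eq:GT} with $g=\Lambda\phi$. Their leading parts add up to
$\int_\Gamma h(\dot\phi+\frac\sigma2\Delta_\Gamma\Lambda\phi)$, which is controlled by \eqref{eq:back} and $\|h\|_1\le Cy$. With
\eqref{eq:phi} and \eqref{eq:rem} we get
\[
\Big|\ddt\int R\vartheta\Big|\le C\Big(y\,\ell^{-5/2-2\beta}+(\sqrt{y\cD}+\|\bu\|_1)\,\ell^{-1-2\beta}
+y^{1+\gamma}\ell^{-3-2\beta}+y^2\ell^{-4-2\beta}\Big).
\]
By \eqref{eq:boot} and $\gamma=2\beta$, the time integral of the last two terms is at most
\[
C_K\big(\eta^{1+\gamma}\ell_0^{-\gamma}+\eta^2\ell_0^{-1-\gamma}\big)\le C_K\eta^{1+\gamma/3}.
\]
At $t=0$, \eqref{eq:H} and Lemma \ref{lem:smooth} give
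$|\int R\vartheta|\le C\eta T^{-\alpha/3}$. At $t=T$ we use \eqref{eq:h2} with $F=S_{\ell_0}G$, for which
$\|F\|_{H^{-1/2}}\le C$. We also use
\[
\Big|\int_\Gamma h\,(G-S_{\ell_0}G)\Big|\le C\ell_0^{1-\beta}\sqrt y\le C_K\eta^{1+\gamma/3},
\]
which follows from Lemmas \ref{lem:smooth} and \ref{lem:height}. Thus, at $t=T$,
\[
\Big|\int R\vartheta-\int_\Gamma hG\Big|\le C\sqrt{\eta\cY(T)}+C_K\eta^{1+\gamma/3}.
\]
Let $\eta$ be so small that $C_K\eta^{\gamma/3}\le1$. We take the supremum over $G$ and use
$\ell^3\ge\lambda(T-t)$ and $\beta\le\frac1{16}$. This yields, for $\alpha\in\{0,\beta\}$,
\begin{equation}\label{eq:hT}
T^{\alpha/3}|h(T)|_\alpha\le C\eta+C\sqrt{\eta\cY(T)}
+C\int_0^T\Big(\frac{\cY(t)}{(T-t)^{7/8}}+\frac{\sqrt{\cY(t)\cD(t)}+\|\bu(t)\|_1}{(T-t)^{3/8}}\Big)dt .
\end{equation}

\emph{Step 3: conclusion.} By Propositions \ref{prop:energy} and \ref{prop:vel}, the function
$\sqrt{\cY\cD}+\|\bu\|_1$ has norm at most $C\cY(t)$ in $L^2(0,t)$ for every $t\le T^*$. Split the
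integral in \eqref{eq:hT} at $(T-\tau)_+$, where $\tau\in(0,1)$. By the Cauchy--Schwarz
inequality it is at most $C\cY(T-\tau)+C\tau^{1/8}\cY(T)$. Now \eqref{eq:h1} bounds $m(T)$ by
the right-hand side of \eqref{eq:hT} as well. Since $\cY$ is nondecreasing, we arrive at
\[
\cY(T)\le C\eta+C\sqrt{\eta\cY(T)}+C\tau^{1/8}\cY(T)+C\cY(T-\tau)\qquad\text{for }T\le T^* .
\]
We fix $\tau$ with $C\tau^{1/8}\le\frac14$ and use Young's inequality. This gives
$\cY(T)\le C\eta+C\cY(T-\tau)$. After finitely many steps, $\cY(T^*)\le C_1\eta$ with $C_1\ge1$
independent of $K$. Choose $K=2C_1$, and then $\eta_0$. By continuity of $m$ we have $T^*=T_0$.
The estimates \eqref{eq:Main} follow from Propositions \ref{prop:energy} and
\ref{prop:vel}, \eqref{eq:r3} and Lemma \ref{lem:GT}. In the Stokes case the bound for $\cG$ also gives
\begin{equation}\label{eq:Ehat}
\widehat E(t)\le2\sigma|\Gamma_t|+C\eta\qquad\text{for all }t\in[0,T_0].
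\end{equation}

For the lower bound let $0<a<\delta$, and compare the means of $c$ over $(0,a)$ and
$(-a,0)$ on a normal line. This gives
$2\le a^{-1}\int_{-a}^a|R|\,dr+\int_{-a}^a|\partial_rc|\,dr$. We integrate over $\Gamma_t$ and use
$\eps\|\nabla c\|_2^2\le2C_0$ to obtain $1\le C(m/a+\sqrt{a/\eps})$. Choosing $a$ as a small
multiple of $\eps$ gives $m\ge\eps/C$. Theorem \ref{Main} is proved.\qed

\subsection{Vanishing Droplets and Hidden Interfaces}

\begin{proof}[Proof of Corollary \ref{cor:sing}]
On $[t_j,t_k)$ the solution satisfies \eqref{eq:w3} with $E_0=\widehat E(t_j)$. Suppose that
\begin{equation}\label{eq:ind}
c^\eps(t_j)\to\chi(t_j)\ \text{ in }L^1(\Omega),\qquad\limsup_{\eps\to0}\widehat E(t_j)\le2\sigma|\Gamma_{t_j}|,
\end{equation}
which is true for $j=0$. If the interface is not empty, Theorem \ref{Main} gives uniform
convergence on $[t_j,T]$ for every $T<t_{j+1}$.

Let $j+1<k$. By monotonicity and \eqref{eq:Ehat}, $\limsup\widehat E(t_{j+1})\le2\sigma|\Gamma_T|$, and we let
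$T\uparrow t_{j+1}$. Next, the functions $z$ are bounded in $BV(\Omega)$ and
$\|c^\eps-z\|_2\le C\sqrt\eps$, uniformly in $t$. So every sequence $c^{\eps_n}(s_n)$ with $\eps_n\to0$ has a
subsequence which converges in $L^1$. By \eqref{eq:w1} and \eqref{eq:w3},
\[
\Big|\int(c^\eps(t)-c^\eps(s))\vartheta\Big|\le C|t-s|^{1/2}\|\nabla\vartheta\|_\infty\qquad\text{for }\vartheta\in C_c^\infty(\Omega).
\]
If $s_n\to t_{j+1}$, this estimate and the continuity of $\chi$ identify the limit as
$\chi(t_{j+1})$. Hence the convergence is uniform on $[t_j,t_{j+1}]$, and \eqref{eq:ind} holds for $j+1$.

If the last interface is empty, then $E^\eps(c^\eps(t))\le\widehat E(t_{k-1})\to0$ for
$t\ge t_{k-1}$. Thus $\|\nabla z\|_1+\|1-z^2\|_1\to0$ uniformly, and by Poincar\'e's inequality
$c^\eps(t)$ is uniformly close in $L^1$ to one of the constants $\pm1$. By continuity in
time it is always the same one.
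\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:counter}]
Let $\Omega^+=\{|x|<r_1\}\cup\{r_2<|x|<1\}$. Then $\mu=\sigma(N-1)/r_1$ in the inner ball and
$\mu=-\sigma(N-1)/r_2$ in the outer shell. With $\bv=0$ and a piecewise constant pressure,
\eqref{eq:limit} reduces to
\[
\dot r_i=-\frac{\sigma(N-1)}2\Big(\frac1{r_1}+\frac1{r_2}\Big)\,r_i^{1-N}
\Big(\int_{r_1}^{r_2}r^{1-N}dr\Big)^{-1}<0,\qquad i=1,2 .
\]
This system is smooth for $0<r_1<r_2$. Its solutions with $r_1(0)=\frac12$ and
$r_2(0)=a\in[\frac34,1]$ exist on a common interval $[0,T_0]$ and depend continuously on
$a$. Let $\chi_a$ be the corresponding phases. For $a<1$ they satisfy Assumption \ref{ass}.

The Cahn--Hilliard equation with the radial initial value \eqref{eq:profile} has a
smooth radial solution \cite{EZ}. With $\bv^\eps=0$ it solves
\eqref{eq:NS}--\eqref{eq:CH2}, because $\mu^\eps\nabla c^\eps$ is a gradient. Let $a_n\uparrow1$. By
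Theorem \ref{Main} we can choose $\eps_n\to0$ such that the left-hand side of
\eqref{eq:Main1}, formed with $\chi_{a_n}$, is at most $1/n$. Then the energies are bounded
and $c^{\eps_n}\to\chi_1$ in $C([0,T_0];L^1)$. We have $\chi_1(0)=\chi_0$, but $r_1(t)<\frac12$ for $t>0$.
\end{proof}

\begin{rem}
We close with the limitations of the result. The example above hides an
interface at the boundary, which the condition $c^\eps=-1$ in (D) does not allow in this form. We
do not know whether under (D) bounded energy and $L^1$-convergence of the initial
values imply convergence to the smooth solution. Corollary \ref{cor:sing} gives no
rate from the first singular time on, and it does not cover pinch-off or
coalescence. We do not claim that the exponent $q'$ in \eqref{eq:Main2} is optimal. Finally, the
connectedness of the phases in the inertial case is used only to quote Theorem
\ref{thm:MS} in its published form.
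\end{rem}

\end{document}
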